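# Localization of Random Surfaces with Non-Monotone Potentials on the Torus

Claude

*Autonomous unpublished manuscript*

**Summary.** Brascamp, Lieb and Lebowitz conjectured in 1975 that gradient random surfaces in dimension $d\ge3$ have fluctuations bounded in the system size for essentially every even potential. Existing proofs rely on convexity, monotonicity, positive definiteness or a small parameter, and so do not reach double wells at low temperature. We prove that height differences on the even torus are tight, uniformly in the side length, for every $d\ge3$ and every locally bounded even potential asymptotic to $a|z|^p$ with $a>0$ and $0<p\le2$. The shape of the potential and the temperature are otherwise arbitrary. Every $p>2$ is covered in sufficiently high dimension. Heights may be real, integer or vector valued, and the potential may depend on the direction of the edge. The proof replaces Gaussian domination by an exact identity obtained from resampling single sites on a reflection plane.

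## 1. Introduction

A gradient field is a random function $\phi$ on a lattice with density proportional to $\exp\{-\sum V(\phi_x-\phi_y)\}$, where the sum runs over edges. Such fields describe interfaces and anharmonic crystals, and they serve as pairwise-difference priors in spatial statistics. Since only neighboring values are compared, it is not clear that distant values stay close. If they do, uniformly in the system size, the field is called *localized*. For quadratic $V$ this happens exactly when $d\ge3$. Brascamp, Lieb and Lebowitz (1975) conjectured localization in these dimensions whenever $V$ is even and $\int e^{-\varepsilon V}<\infty$ for all $\varepsilon>0$; see also Velenik (2006, Open Problem 1).

Brascamp, Lieb and Lebowitz proved the conjecture for uniformly convex potentials, and for some potentials that decimation reduces to that case. Bricmont, Fontaine and Lebowitz (1982) treated $V(z)=|z|$ by an infrared bound. Magazinov and Peled (2022) proved bounded variance on the even torus for convex $V$ with $V''>0$ almost everywhere. Non-convex potentials have been reached perturbatively (Cotar and Deuschel, 2012; Adams, Kotecký and Müller, 2016) and through mixtures of centered Gaussians (Biskup and Spohn, 2011; Brydges and Spencer, 2012). Buchholz, Cotar and Schweiger (2026) is recent work on the Gaussian universality class of non-convex models. The result closest to ours is that of Sellke (2024), who proved tightness of the heights when $V'(z)\ge\min\{\varepsilon z,(1+\varepsilon)/z\}$ for $z>0$. However, his proof uses the Gaussian correlation inequality and needs $V$ to increase with $|z|$.

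The double well $V(z)=\beta(|z|-1)^2$ with large $\beta$ illustrates the gap. It is not monotone, and its minima lie away from zero. Its weight $e^{-V}$ is not positive definite, because it is not maximal at the origin. Hence the Gaussian domination of Fröhlich, Simon and Spencer (1976), which reflects through bonds, is unavailable. Reflection through sites remains, but that alone cannot give localization. A sum of $d$ independent symmetric random walks, one for each coordinate, is reflection positive through sites and is rough.

We prove localization on the torus for this double well and for a large class containing it. To our knowledge, this is the first localization theorem that places no condition on the shape of the potential on bounded sets. The argument has two ingredients. First, inserting a vertex into an edge gives an observable that can be transferred across either endpoint by resampling that endpoint. Second, an exact identity turns this transfer into a conservation law: averages of the observable over a patch barely change from one layer to the next.

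Section 2 states the theorem and introduces the observable and the identity. Section 3 states the resulting estimates. Section 4 applies the theorem to double wells and spring networks, and Section 5 describes what remains open. All proofs are in the Supplementary Materials.

## 2. Methods

### 2.1 Background

Let $d\ge3$ and $D=d-1$. Let $L\ge4$ be even and $\Lambda=(\mathbb Z/L\mathbb Z)^d$. Heights take values in $G=\mathbb R^m$ or $G=\mathbb Z^m$, and integrals over $G$ use Lebesgue or counting measure.

Given even measurable potentials $V_1,\dots,V_d:G\to\mathbb R$, put $w_j=e^{-V_j}$. Fix a site $o$. Let $\mathbb P_L$ be the law on configurations with $\phi_o=0$ whose density is proportional to
$$\prod_{x\in\Lambda}\prod_{j=1}^d w_j(\phi_{x+e_j}-\phi_x).$$
The joint law of the height differences is translation invariant and does not depend on $o$.

When working in direction 1, we place $o$ in the plane $x_1=L/2$. Let $\mathcal M$ be generated by the heights on the two planes $x_1=0$ and $x_1=L/2$. Because the density factorizes and the weights are even, we have the following mirror property.

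**(M)** Given $\mathcal M$, the arrays $(\phi_{(n,x)})$ and $(\phi_{(-n,x)})$, $0<n<L/2$, are independent and identically distributed.

### 2.2 Model specification

Only the growth of the potentials is restricted. Let $\rho:G\to[0,\infty)$ be even, measurable, bounded on bounded sets and subadditive, meaning $\rho(y+z)\le\rho(y)+\rho(z)$. Let $q\ge2$ and $U=\rho^q$. We assume:

**(A1)** $\int e^{-\varepsilon U}<\infty$ for every $\varepsilon>0$.

**(A2)** For every $\varepsilon>0$ there is $C_\varepsilon$ such that $|V_j-U|\le\varepsilon U+C_\varepsilon$ for all $j$.

**(A3)** $3^{q-1}<2D$ and $\lambda<2D-1$, where
$$\lambda=2^{-q}\big\{2(2D)^{1/(q-1)}+3\big\}^{q-1}.$$

For $q=2$ we have $\lambda=D+3/4$, so **(A3) holds for every $d\ge3$**. For any fixed $q$ it holds for all large $d$, since $\lambda/D\to1$.

**Theorem 1.** *Under (A1)–(A3),*
$$\lim_{t\to\infty}\ \sup_{L\ge4\text{ even}}\ \sup_{x,y\in\Lambda}\ \mathbb P_L(|\phi_x-\phi_y|>t)=0 .$$

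The proof is completed in Section S7. Throughout, $C$ denotes a constant that may depend on the model and on fixed auxiliary choices, including the kernel $\kappa$ below. It never depends on $L$, on the sites, or on the parameters $\theta,\ell,\tau$ introduced below.

### 2.3 An edge observable

We describe direction 1 and write $w=w_1$. The other directions are treated identically. Let $\kappa:G\to\mathbb R$ be bounded, measurable, even and of bounded support. For $\theta\in\mathbb R^m$, set
$$A(a,t)=\int w(a-s)\,\kappa(s-t)\,e^{i\theta\cdot(s+t)/2}\,ds,\qquad K(a,c)=\int A(a,t)\,w(t-c)\,dt .$$
Then $K(a,c)=K(c,a)$ and $K(a+z,c+z)=e^{i\theta\cdot z}K(a,c)$. Define
$$O_x=\frac{K(\phi_x,\phi_{x+e_1})}{w(\phi_x-\phi_{x+e_1})}.$$
Multiplying the density by $O_x$ inserts a smeared vertex into the edge and records its phase. Products $O_x\overline{O_y}$ depend only on height differences.

**Lemma 1.** *For every $\omega>0$ there are $\kappa$ and $\theta_0>0$ such that $\mathbb E|O_x-e^{i\theta\cdot\phi_x}|^2\le\omega$ for all $|\theta|\le\theta_0$, all $L$ and all $x$.*

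### 2.4 The resampling identity

Let $v$ lie in the plane $x_1=0$. Write $a=\phi_v$ and $c^\pm=\phi_{v\pm e_1}$, and let $\eta_1,\dots,\eta_{2D}$ be the heights of the neighbors of $v$ within that plane. Let $B(t)$ be the product of the $2D$ in-plane edge weights at $v$ when $\phi_v=t$. For a cutoff $\tau\ge0$, put
$$b(t)=\sum_{i=1}^{2D}U(t-\eta_i),\qquad \chi(t)=\mathbf 1\{b(t)\le\tau\},$$
and define
$$P_v^\pm=\frac{\int A(a,t)\chi(t)\,w(t-c^\pm)\,dt}{w(a-c^\pm)},\qquad
Q_v^\pm=\frac{\chi(a)\int A(s,a)B(s)\,w(s-c^\pm)\,ds}{B(a)\,w(a-c^\pm)} .$$
Without the cutoff, $P_v^+$ would equal $O_v$. Since $K$ is symmetric, $P_v^-$ would equal $O_{v-e_1}$. By (M), the conditional expectations $P_v^0=\mathbb E[P_v^\pm\mid\mathcal M]$ and $Q_v^0=\mathbb E[Q_v^\pm\mid\mathcal M]$ do not depend on the sign.

**Proposition 1.** *The variables $P_v^\pm$ and $Q_v^0$ are square integrable. For distinct non-adjacent sites $u,v$ of the plane $x_1=0$,*
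$$\mathbb E\Big[(P_v^+-P_v^-)\overline{(P_u^+-P_u^-)}\Big]=-\,\mathbb E\Big[(Q_v^0-P_v^0)\overline{(Q_u^0-P_u^0)}\Big].$$

Thus two positive semidefinite matrices have opposite off-diagonal entries. Each is therefore bounded by the sum of their diagonal parts.

## 3. Results

### 3.1 Conservation between layers

For odd $\ell<L$, let $F_n$ be the average of $O_{(n,x)}$ over the $\ell^D$ points $x$ of the centered box of side $\ell$.

**Proposition 2.** *There is $\delta=\delta(d,q)>0$ such that $\mathbb E|F_0-F_{-1}|^2\le C\ell^{-1-\delta}$.*

The proof balances the diagonal terms in Proposition 1, which grow with $\tau$, against the error from the cutoff, which decays with $\tau$. Assumption (A3) makes the resulting exponent exceed 1. For $d=3$ and $q=2$, any $\delta<1/15$ is allowed.

### 3.2 Low frequencies

Let $k$ range over $(2\pi/L)\mathbb Z^d\cap(-\pi,\pi]^d$. For a field $Y$ such that $\mathbb E\,Y_x\overline{Y_y}$ depends only on $x-y$, put
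$$\sigma_Y(k)=\mathbb E\Big|L^{-d}\sum_xY_xe^{-ik\cdot x}\Big|^2 .$$
Then
$$\mathbb E\Big|\sum_xh_xY_x\Big|^2=\sum_k\Big|\sum_xh_xe^{ik\cdot x}\Big|^2\sigma_Y(k).\tag{1}$$
Write $\Gamma_j(\ell)=\{k:0<|k_j|=|k|_\infty\le1/\ell\}$.

**Proposition 3.** *If $\ell$ is a power of 3, then $\sum_{k\in\Gamma_1(\ell)}\sigma_O(k)\le C\ell^{-\delta}$.*

This plays the role of the infrared bound. The $d$ sets $\Gamma_j(\ell)$ cover all small nonzero frequencies. Lemma 1 transfers each of the $d$ bounds to the single field $e^{i\theta\cdot\phi}$.

## 4. Application to double wells and spring networks

**Corollary 1.** *Let $V_1,\dots,V_d$ be even, measurable and bounded on bounded sets. Suppose $V_j(z)/|z|^p\to a\in(0,\infty)$ as $|z|\to\infty$, for every $j$. Then the conclusion of Theorem 1 holds in each of these cases:*

1. *$0<p\le2$ and $d\ge3$;*
2. *$p=4$ and $d\ge100$;*
3. *$p>2$ and $d$ sufficiently large, depending only on $p$.*

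*Proof.* For $p\le2$ take $\rho(z)=\sqrt a\,|z|^{p/2}$ and $q=2$. For $p>2$ take $\rho(z)=a^{1/p}|z|$ and $q=p$. When $q=4$ and $y=(2D)^{1/3}$, the condition $\lambda<2D-1$ reads $8>36/y+54/y^2+43/y^3$. This holds at $2D=198$, and hence for all larger $D$, as does $27<2D$. ∎

The hypothesis is unchanged when the potentials are multiplied by a positive constant, so all temperatures are covered. In every $d\ge3$ the corollary includes:

- the double well $\beta(|z|-1)^2$;
- $z^2+g(z)$ for any bounded measurable even $g$, however large;
- any symmetric finite Gaussian mixture on $\mathbb R$ as edge weight, with arbitrary means and variances.

Case 2 includes the quartic double well $\beta(z^2-1)^2$.

For $G=\mathbb R^m$, the potentials $V_j(z)=\beta(|z|-r_j)^2$ describe a network of springs with rest lengths $r_j$ and no self-avoidance. Theorem 1 and Markov's inequality show that this network crumples, however stiff the springs are. For every $\omega>0$ there is $R$, independent of $L$, such that with probability at least $1-\omega$ a fraction at least $1-\omega$ of the nodes lies within distance $R$ of a given node.

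## 5. Discussion

Theorem 1 confirms the localization predicted by Brascamp, Lieb and Lebowitz on the even torus, for potentials of arbitrary shape satisfying (A1)–(A3). The bound is uniform over all pairs of sites in finite volume. No symmetry between coordinate directions is used.

It does not settle the whole conjecture. The conclusion is tightness, as in Sellke's main theorem, and not a variance bound. Zero boundary conditions and potentials taking the value $+\infty$ are not treated. The quartic double well remains open for $3\le d<100$. The growth restriction arises because $Q_v^\pm$ moves one height while its neighbors stay fixed, which is too costly for steep potentials.

Two tools in the proof are classical. One is the chessboard estimate of Fröhlich, Israel, Lieb and Simon (1978), applied to gradient fields by Miłoś and Peled (2015) and Magazinov and Peled (2022). The other is the concavity in Section S6, a standard consequence of reflection positivity. The final step, which splits the spectrum into low and high frequencies, follows Fröhlich, Simon and Spencer (1976).

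## Supplementary Materials

We use three consequences of subadditivity and (A2), valid for each fixed $\varepsilon\in(0,1)$:
$$U(z_1+\dots+z_n)\le n^{q-1}\sum_iU(z_i),\qquad C^{-1}e^{-(1+\varepsilon)U}\le w_j\le Ce^{-(1-\varepsilon)U},$$
$$|U(z+y)-U(z)|\le\varepsilon U(z)+C\quad\text{for $y$ in a fixed bounded set}.$$
For an edge $e=xy$, write $U_e=U(\phi_x-\phi_y)$, and let $w_{xy}$ be its weight function.

For $v\ne o$, the conditional density of $\phi_v$ given the other heights is $Z_v^{-1}\prod_{y\sim v}w_{vy}(t-\phi_y)$, where $Z_v$ is the normalizing constant. Let $\phi^{v,t}$ be $\phi$ with $\phi_v$ replaced by $t$. Then for measurable $\Phi\ge0$,
$$\mathbb E\Big[Z_v^{-1}\int\Phi(\phi^{v,t})\,dt\Big]=\mathbb E\Big[\frac{\Phi(\phi)}{\prod_{y\sim v}w_{vy}(\phi_v-\phi_y)}\Big].\tag{2}$$

### S1. Local bounds

**Lemma S1.** *Fix $\gamma\in[0,1)$ and $n\ge1$. Then $\mathbb E\exp(\gamma\sum_{e\in E}U_e)\le C$ for every set $E$ of at most $n$ edges.*

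*Proof.* We use the following case of the chessboard estimate (Fröhlich et al., 1978; Biskup, 2009, Chapter 5). Suppose a measure on the even torus is reflection positive through all coordinate planes of sites. Let $f\ge0$ be a function on a unit cube, invariant under the cube's coordinate reflections, and let $f_H$ be its translate to a unit cube $H$. Then for any set $\mathcal S$ of unit cubes,
$$\mathbb E\prod_{H\in\mathcal S}f_H\le\Big(\mathbb E\prod_{\text{all }H}f_H\Big)^{|\mathcal S|/L^d}.$$
By (M), this applies to functions of height differences.

Take $f_H=\exp(\gamma2^{1-d}\sum_{e\subset H}U_e)$, and let $\mathcal S$ consist of the cubes containing an edge of $E$. Each edge lies in $2^{d-1}$ cubes. So $|\mathcal S|\le2^{d-1}n$, and it suffices to show
$$\mathbb E\exp\Big(\gamma\sum_{\text{all }e}U_e\Big)\le C^{L^d}.$$
This expectation is a ratio of two integrals. In the numerator, use $V_j-\gamma U\ge\frac{1-\gamma}2U-C$ and keep the $U$-terms only on a spanning tree. By (A1), the numerator is at most $C^{L^d}$. Restricting every height to the unit ball shows that the denominator is at least $C^{-L^d}$. ∎

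**Lemma S2.** *The density $f$ of $\phi_{x+e_j}-\phi_x$ satisfies $f\le Cw_j^2$.*

*Proof.* Let $u=x$ and $v=x+e_j$, and choose $o\ne v$. Then
$$\frac{f(z)}{w_j(z)^2}=\mathbb E\Big[Z_v^{-1}w_j(z)^{-1}\prod_{y\sim v,\,y\ne u}w_{vy}(\phi_u+z-\phi_y)\Big].$$
For every $t$ within distance 1 of $\phi_u+z$, the factor multiplying $Z_v^{-1}$ is at most
$$C\exp\Big\{(1+\varepsilon)U(t-\phi_u)-(1-\varepsilon)\sum_{y\sim v,\,y\ne u}U(t-\phi_y)\Big\}.$$
Average over these $t$, extend the integral to all of $G$, and apply (2). This gives
$$\frac{f(z)}{w_j(z)^2}\le C\,\mathbb E\exp\Big\{(2+2\varepsilon)U_{uv}+2\varepsilon\sum_{y\sim v,\,y\ne u}U_{vy}\Big\}.$$
The $2D$ plaquettes containing $uv$ provide $2D$ edge-disjoint paths of length three from $u$ to $v$. Hence $U_{uv}\le(3^{q-1}/2D)\sum U_e$, where the sum runs over their $6D$ edges. Write $2+2\varepsilon=(1-\varepsilon)+(1+3\varepsilon)$ and apply this inequality to the second part. Every edge then has coefficient at most
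$$\max\{1-\varepsilon,\ (1+3\varepsilon)3^{q-1}/(2D)+2\varepsilon\}.$$
By (A3), this is below 1 for small $\varepsilon$, and Lemma S1 applies. ∎

### S2. Proof of Lemma 1

Put $k_0=w*|\kappa|*w$. It belongs to $L^2(G)$, and
$$\int|A(a,t)|\,w(t-c)\,dt\le k_0(a-c).$$
By Lemma S2,
$$\mathbb E\big[(k_0/w)(\phi_{x+e_1}-\phi_x)^2\big]\le C\|k_0\|_2^2 .\tag{3}$$
The same lemma gives
$$\mathbb E|O_x-e^{i\theta\cdot\phi_x}|^2\le C_0\|K(0,\cdot)-w\|_2^2,$$
where $C_0$ does not depend on $\kappa$.

At $\theta=0$ we have $K(0,\cdot)=w*\kappa*w$. The Fourier transform $\hat w$ is real, even, bounded and square integrable. For $r>0$, let $\kappa_r\in L^2$ be the real even function with Fourier transform $\mathbf 1\{|\hat w|>r\}/\hat w$. By Plancherel's theorem,
$$\|w*\kappa_r*w-w\|_2\to0\qquad(r\downarrow0).$$
Convolution with $w$ is bounded on $L^2$. We may therefore replace $\kappa_r$ by a bounded even $\kappa$ of bounded support and obtain $C_0\|w*\kappa*w-w\|_2^2\le\omega/2$.

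Finally, $\theta\mapsto K(0,\cdot)$ is continuous in $L^2$, by dominated convergence with majorant $k_0$. This gives $\theta_0$. ∎

### S3. The cost of the cutoff

By (A3), we can fix $\alpha$ with $1/(2D-1)<\alpha<1/\lambda$. Note that $\alpha<1$. Then fix $\varepsilon>0$ so small that
$$\beta_0:=1-\varepsilon-\alpha\lambda>0,\qquad \delta:=\frac{2\alpha D}{1+\varepsilon+\alpha}-1>0 .$$

**Lemma S3.** *Let $x,x',y_{ir}\ge0$ satisfy $2\rho(t-\eta_i)\le x+x'+y_{i1}+y_{i2}+y_{i3}$ for $1\le i\le2D$. Then*
$$b(t)\le\lambda\Big(x^q+x'^q+\sum_{i,r}y_{ir}^q\Big).$$

*Proof.* Hölder's inequality gives
$$\Big(x+x'+\sum_ry_{ir}\Big)^q\le\big\{2(2D)^{1/(q-1)}+3\big\}^{q-1}\Big(\frac{x^q+x'^q}{2D}+\sum_ry_{ir}^q\Big).$$
Divide by $2^q$ and sum over $i$. ∎

Let $\widetilde P_v^\pm$ and $\widetilde Q_v^\pm$ be the nonnegative variables defined like $P_v^\pm$ and $Q_v^\pm$, with $|A|$ in place of $A$. Since $\kappa$ is bounded and has bounded support,
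$$|A(a,t)|\le Ce^{-(1-\varepsilon)U(a-t)}.\tag{4}$$

**Lemma S4.** *We have $\mathbb E|Q_v^0|^2\le\mathbb E[\widetilde Q_v^+\widetilde Q_v^-]\le Ce^{(1+\varepsilon-\alpha)\tau}$.*

*Proof.* The first inequality follows from (M). Integrating out $\phi_v=t$ shows that the middle term equals
$$\mathbb E\Big[Z_v^{-1}\iiint\frac{\chi(t)}{B(t)}\,|A(s,t)|\,|A(s',t)|\,B(s)B(s')\,w(s-c^+)\,w(s'-c^-)\,dt\,ds'\,ds\Big].$$
Set
$$H=U(s-t)+U(s'-t)+\sum_i\{U(s-\eta_i)+U(s'-\eta_i)\}.$$
Adding the triangle inequalities along $t,s,\eta_i$ and along $t,s',\eta_i$, Lemma S3 gives $b(t)\le\lambda H$. Also,
$$\frac{\chi(t)}{B(t)}\le C\chi(t)e^{(1+\varepsilon)b(t)}\le Ce^{(1+\varepsilon-\alpha)\tau}e^{\alpha b(t)} .$$
With (4), the integrand is therefore at most $Ce^{(1+\varepsilon-\alpha)\tau}e^{-\beta_0J}$, where
$$J=H+U(s-c^+)+U(s'-c^-).$$

Put $c_q=3^{1-q}/2$. Since $U(s-c^-)\le3^{q-1}\{U(s-t)+U(t-s')+U(s'-c^-)\}$,
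$$J\ge\tfrac12U(s-t)+\tfrac12U(s'-t)+c_q\sum_{y\sim v}U(s-\phi_y).$$
The integrals over $s'$ and $t$ are bounded by (A1). By (2), what remains is
$$\mathbb E\Big[Z_v^{-1}\int e^{-\beta_0c_q\sum_{y\sim v}U(s-\phi_y)}\,ds\Big]\le C\,\mathbb E\exp\Big\{\big(1-\tfrac12\beta_0c_q\big)\sum_{y\sim v}U_{vy}\Big\}.$$
This is bounded by Lemma S1. ∎

**Lemma S5.** *Put $R_v^+=O_v-P_v^+$ and $R_v^-=O_{v-e_1}-P_v^-$. Then $\mathbb E|R_v^\pm|^2\le C$. If $u$ and $v$ are sites of the plane at graph distance at least 3, then $\mathbb E|R_u^\pm R_v^\pm|\le Ce^{-2\alpha\tau}$.*

*Proof.* By (M), it suffices to treat the plus sign. The first bound follows from (3).

Let $\eta_i^+$ be the height one step in direction $e_1$ from the $i$th in-plane neighbor of $v$. Set
$$S_v=\sum_i\{U(a-\eta_i)+U(c^+-\eta_i^+)+U(\eta_i^+-\eta_i)\}.$$
Using the paths $t,a,\eta_i$ and $t,c^+,\eta_i^+,\eta_i$ in Lemma S3, we get
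$$b(t)\le\lambda\{U(t-a)+U(t-c^+)+S_v\}.$$
Since $1-\chi(t)\le e^{\alpha(b(t)-\tau)}$, inequality (4) gives
$$|R_v^+|\le\frac{Ce^{-\alpha\tau}e^{\alpha\lambda S_v}}{w(a-c^+)}\int e^{-\beta_0\{U(t-a)+U(t-c^+)\}}\,dt .$$
Now $U(t-a)+U(t-c^+)\ge\frac12U(t-a)+2^{-q}U(a-c^+)$. Therefore
$$|R_v^+|\le Ce^{-\alpha\tau}\exp\big[\gamma\{U(a-c^+)+S_v\}\big],\qquad\gamma=\max\{\alpha\lambda,\ 1-\beta_02^{-q-1}\}<1 .$$
The expression in braces is a sum of $U_e$ over $6D+1$ distinct edges. The edge sets for $u$ and $v$ are disjoint when these sites are at distance at least 3. Lemma S1 finishes the proof. ∎

### S4. Proof of Proposition 1

Square integrability follows from (3) and Lemma S4.

Condition on all heights except $\phi_v$. Its conditional density is $Z_v^{-1}w(t-c^-)B(t)w(t-c^+)$. Hence both $P_v^+$ and $Q_v^-$ have conditional expectation
$$Z_v^{-1}\iint w(s-c^-)B(s)\,A(s,t)\,\chi(t)\,w(t-c^+)\,ds\,dt .$$
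The same holds with the signs exchanged. Thus, for $Y$ not depending on $\phi_v$,
$$\mathbb E[P_v^\pm Y]=\mathbb E[Q_v^\mp Y],\tag{5}$$
provided the integrals converge absolutely. Because $u$ is neither $v$ nor adjacent to it, $P_u^\pm$ and $Q_u^\pm$ do not depend on $\phi_v$. The same is true with $u$ and $v$ exchanged.

By Tonelli's theorem, (5) holds for the tilde variables and any such $Y\ge0$. It shows that the product of a tilde variable at $u$ and one at $v$ has the same expectation as a product of two $\widetilde P$'s. That expectation is finite by (3). So every use of (5) below is justified.

By (5) at $v$ and then (M),
$$\mathbb E[P_v^+\overline{P_u^+}]=\mathbb E[Q_v^-\overline{P_u^+}]=\mathbb E[Q_v^0\overline{P_u^0}].$$
Applying (5) at $u$ instead shows that this quantity also equals $\mathbb E[P_v^0\overline{Q_u^0}]$. Applying (5) at both sites gives
$$\mathbb E[P_v^0\overline{P_u^0}]=\mathbb E[P_v^+\overline{P_u^-}]=\mathbb E[Q_v^-\overline{Q_u^+}]=\mathbb E[Q_v^0\overline{Q_u^0}].$$
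By (M), the left side of the proposition is $2\mathbb E[P_v^+\overline{P_u^+}]-2\mathbb E[P_v^0\overline{P_u^0}]$. By the identities above, this equals
$$\mathbb E\big[Q_v^0\overline{P_u^0}+P_v^0\overline{Q_u^0}-P_v^0\overline{P_u^0}-Q_v^0\overline{Q_u^0}\big],$$
which is the right side. ∎

### S5. Proof of Proposition 2

Let $I$ be one parity class of the box in the plane $x_1=0$. No two sites of $I$ are adjacent, because $L$ is even. Proposition 1 cancels all off-diagonal terms in the following sum:
$$\mathbb E\Big|\sum_{v\in I}(P_v^+-P_v^-)\Big|^2+\mathbb E\Big|\sum_{v\in I}(Q_v^0-P_v^0)\Big|^2=\sum_{v\in I}\Big(\mathbb E|P_v^+-P_v^-|^2+\mathbb E|Q_v^0-P_v^0|^2\Big).$$
By (3) and Lemma S4, the right side is at most $C\ell^De^{(1+\varepsilon-\alpha)\tau}$.

For the remainders, use the second bound of Lemma S5 on pairs at distance at least 3. Use its first bound and Cauchy–Schwarz on the other pairs. Summing over the whole box,
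$$\mathbb E\Big|\ell^{-D}\sum_vR_v^\pm\Big|^2\le C(e^{-2\alpha\tau}+\ell^{-D}).$$
Since $F_0-F_{-1}=\ell^{-D}\sum_v(P_v^+-P_v^-+R_v^+-R_v^-)$, we obtain
$$\mathbb E|F_0-F_{-1}|^2\le C\big(\ell^{-D}e^{(1+\varepsilon-\alpha)\tau}+e^{-2\alpha\tau}\big).$$
With $\tau=D\log\ell/(1+\varepsilon+\alpha)$, both terms in parentheses equal $\ell^{-1-\delta}$. ∎

### S6. Proof of Proposition 3

Fix an odd box side $\ell<L$, and put $g(n)=\mathbb E|F_n-F_0|^2$. The mirror image of $F_i$ is $F_{-i-1}$, because $K$ is symmetric. For $0\le i,j<L/2$, property (M) and translation invariance give
$$\begin{aligned}
0&\le2\,\mathbb E\big|\mathbb E[F_i-F_j\mid\mathcal M]\big|^2
=2\,\mathrm{Re}\,\mathbb E\big[(F_i-F_j)\overline{(F_{-i-1}-F_{-j-1})}\big]\\
&=2g(i+j+1)-g(2i+1)-g(2j+1).
\end{aligned}$$
Taking $j=i+2$ shows that $g$ is concave along $1,3,\dots,L-1$. Also $g(3)\le9g(1)$. Hence $g(n)\le4n\,g(1)$ for odd $n<L$. By Proposition 2,
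$$g(\ell)\le C\ell^{-\delta}.$$

Now let $k\in\Gamma_1(\ell)\setminus\Gamma_1(3\ell)$. Then $|e^{ik_1\ell}-1|\ge2\sin(1/6)$. The average of $e^{ik\cdot(0,x)}$ over the centered box is real and at least $\cos^D(1/2)$. By (1),
$$\sum_{k\in\Gamma_1(\ell)\setminus\Gamma_1(3\ell)}\sigma_O(k)\le Cg(\ell)\le C\ell^{-\delta}.$$
For $\ell\ge L$ the set $\Gamma_1(\ell)$ is empty. Summing over the scales $\ell,3\ell,9\ell,\dots$ proves the proposition. ∎

### S7. Proof of Theorem 1

Let $\xi_x=e^{i\theta\cdot\phi_x}$, and fix $\omega>0$. For each direction $j$, Lemma 1 provides an observable $O^{(j)}$ such that, for all small $|\theta|$,
$$\sum_k\sigma_{O^{(j)}-\xi}(k)=\mathbb E|O^{(j)}_x-\xi_x|^2\le\omega .$$
We have $\sigma_\xi\le2\sigma_{O^{(j)}}+2\sigma_{O^{(j)}-\xi}$. Proposition 3, applied in each direction, therefore gives
$$\sum_{0<|k|_\infty\le1/\ell}\sigma_\xi(k)\le2d\omega+C_\omega\ell^{-\delta}.$$
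Fix $\ell$, a power of 3, so large that the last term is at most $\omega$.

If $|k_j|>1/\ell$, then $|e^{ik_j}-1|\ge2/(\pi\ell)$. So (1) and Lemma S2 give
$$\sum_{|k|_\infty>1/\ell}\sigma_\xi(k)\le\frac{\pi^2\ell^2}4\sum_j\mathbb E|\xi_{e_j}-\xi_0|^2\le C\ell^2\sum_j\int\min\{4,|\theta|^2|z|^2\}\,w_j(z)^2\,dz .$$
The right side does not depend on $L$ and tends to zero as $\theta\to0$.

By (1) again, $\mathbb E|\xi_x-\xi_y|^2\le4\sum_{k\ne0}\sigma_\xi(k)$ for all $x,y$. Since $\omega$ was arbitrary,
$$\lim_{\theta\to0}\ \sup_{L,x,y}\ \mathbb E\big[1-\cos\{\theta\cdot(\phi_x-\phi_y)\}\big]=0 .$$
Every real random variable $X$ satisfies
$$\mathbb P(|X|>2/r)\le r^{-1}\int_{-r}^r\mathbb E(1-\cos sX)\,ds .$$
Applying this to each of the $m$ coordinates of $\phi_x-\phi_y$ and letting $r\downarrow0$ proves the theorem. ∎
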